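# Sampling Triangle-Free Graphs at Every Density: Metastable Mixing Across the Critical Window

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study sampling from $G(n,p)$ conditioned to be triangle-free. Jenssen, Perkins, Potukuchi and Simkin gave polynomial-time algorithms for $p\le c_0/\sqrt n$ and $p\ge C_0/\sqrt n$, where $c_0$ is small and $C_0$ is large. We close the window between these ranges, which contains the phase transition. For every $C$ and all $p\le C/\sqrt n$, we give a polynomial-time sampler and a polynomial-time approximation of the probability of triangle-freeness. Below the transition, the ordinary Glauber dynamics started from the empty graph suffices. The proof follows the metastable mixing strategy of Bresler, Nagaraj and Nichani, with a curvature argument in place of path coupling.

## 1 Introduction

Given $p\in(0,1)$, write $\lambda=p/(1-p)=c/\sqrt n$. The law of $G(n,p)$ conditioned to be triangle-free is
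$$\mu(G)=\frac{\lambda^{|G|}}{Z}\,\mathbf 1\{G\text{ is triangle-free}\},$$
where $|G|$ is the number of edges. The conditioning event has probability $(1-p)^{\binom n2}Z$. We want to sample from $\mu$ and approximate $Z$ in polynomial time. The natural tool is the following chain.

**Definition 1.1 (Glauber dynamics).** Let $\pi$ be a distribution on graphs whose support $\Omega$ is closed under deleting edges. Put $r_e(G)=\pi(G+e)/\pi(G)$ for $e\notin G$, and $r_e(G)=0$ for $e\in G$. The Glauber dynamics for $\pi$ deletes each edge at rate $1$ and adds each pair $e$ at rate $r_e(G)$.

This chain is reversible for $\pi$. In our examples, a unit of time costs $O(n^2)$ single-pair updates. The best previous result we know is the following.

**Theorem 1.2 ([13]).** There are constants $c_0,C_0>0$ such that the following holds for every fixed $\delta>0$. If $p\le c_0/\sqrt n$ or $p\ge C_0/\sqrt n$, then in randomized time polynomial in $n$ one can sample from $\mu$ within total variation distance $\delta$, and approximate $Z$ within a factor $1\pm\delta$.

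The remaining window presents two obstacles. First, a typical graph changes there from quasirandom to nearly bipartite, and both kinds can be metastable. Second, coupling arguments stop contracting well before the transition. A quasirandom sample has density $q/\sqrt n$, where $q=ce^{-q^2}$, and one disagreement creates about $2q^2$ others. This exceeds $1$ once $c>1.17$, while the transition is near $c=4.34$.

Bresler, Nagaraj and Nichani [5] overcame the first kind of obstacle for dense ferromagnetic exponential random graphs. They discard rare states and mix only within a phase. A large deviation estimate locates the phases in the cut metric, and a cavity argument upgrades this to control of every vertex. We carry out this program for $\mu$, which is sparse and repulsive. Theorems 1.2 and 3.1 together give the following.

**Theorem 1.3.** The conclusion of Theorem 1.2 holds for all $p\in(0,1)$.

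### 1.1 Overview and Proof Sketch

**Curvature in place of coupling.** A Bochner identity bounds the spectral gap by a curvature that depends on the least eigenvalue of the current graph. This curvature is negative at some states. We show that bounded negative curvature is harmless on a set that no function of bounded Dirichlet energy charges (Section 4).

**Isolating the phases.** We isolate the quasirandom phase by penalizing excess 4-cycles. The penalized mean-field equation then has only a constant solution (Section 6). We isolate a nearly bipartite phase by bounding the degrees inside each side (Section 7).

**The cavity method.** Cut-metric estimates say nothing about individual vertices. We control each vertex by freezing the rest of the graph. This gives positive curvature in the bipartite phase, and it shows that the phases cover almost all of $\mu$ (Section 8).

### 1.2 Discussion and Future Work

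As in [5], discarding rare states limits the accuracy, here to $\exp(-n^{1/4})$. We have not optimized the running time. We do not treat graphs with a prescribed number of edges, or other forbidden subgraphs.

### 1.3 Related Work

The Bochner identity comes from [15, 4]. A least-eigenvalue criterion for the hard-core model beyond uniqueness appears in [8]. Tolerating small regions of negative curvature has a Riemannian precedent [10], and our transient sets are related to the locally stationary distributions of [17]. Deriving mean-field equations from reversibility follows [6]. The decomposition into a bipartition and sparse defects is from [12, 13]. Lemma 4.5 is an inhomogeneous version of a familiar estimate for the triangle-free process [2].

Large deviations at this density are studied in [14] and by Kwan and Pham [16]. The variational problem in Section 8 is the Lagrangian form of Zhao's lower-tail problem [21], recently studied by Chin [9] and by Huang and Li [11]. We claim no novelty for the statements of Propositions 8.1 and 8.2, and prove them in the form we need. The contribution of this paper is the sampling, counting and mixing results.

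## 2 Background and Notation

### 2.1 Kernels

A kernel is a bounded symmetric measurable function on $[0,1]^2$. We regard $n\times n$ matrices as step functions. Juxtaposition $UW$ and powers $W^k$ are **operator** products. The product $U\cdot W$ and functions such as $\exp$ are pointwise. The cut norm is $\|U\|_\square=\sup_{S,T}|\int_{S\times T}U|$. We use these standard facts [3, 7, 18].

- **(K1)** $\|U\|_\square\le\|U\|_{op}\le\|U\|_2$ and $\|UW\|_2\le\|U\|_{op}\|W\|_2$. If $|U|\le M$, then $\|U\|_{op}=O_M(\|U\|_\square^{1/2})$.
- **(K2)** If $0\le W\le M$, pointwise multiplication by $W^2$ or $W^3$ increases cut norms by at most a constant factor, since these are averages of bounded products $f(x)g(y)$. By power series, the same holds for their exponentials.
- **(K3)** Uniformly bounded kernels form a compact set in the cut norm, up to relabeling. For continuous concave $h$, the functional $\int h(W)$ is upper semicontinuous. Two bounded $n\times n$ matrices that are close up to relabeling are close up to a permutation.
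- **(K4)** A bounded matrix is within $O((\log m)^{-1/2})$ in cut norm of its average over some partition into at most $m$ parts.

For a graph $G$, let $A=A(G)$ be $\sqrt n$ times its adjacency matrix, and let $\rho=\int A$. Let $\mathsf O$ be the indicator of pairs of distinct vertices with no common neighbor. Let $n^2c_4(G)$ be the number of labeled 4-cycles, and write $\nabla_eg(G)=g(G+e)-g(G)$. If all degrees are $O(\sqrt n)$ and $e\notin G$, then
$$\|A\|_{op}=O(1),\qquad \|A^2\|_2^2=c_4+O(1),\qquad \nabla_ec_4=8n^{-3/2}A^3(e)=O(1/n).\tag{1}$$

### 2.2 Glauber Dynamics

Reversibility gives, for every function $\Phi$,
$$\mathbb E_\pi\sum_{e\in G}\Phi(G,e)=\mathbb E_\pi\sum_e r_e(G)\Phi(G+e,e).\tag{2}$$
The Dirichlet form is $\mathcal E(g)=\mathbb E_\pi\sum_er_e(\nabla_eg)^2$. We write $\pi^e=\pi(\cdot\mid e\in G)$, and $\mathcal E^e$ for the Dirichlet form of the dynamics with $e$ pinned present.

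### 2.3 Notation

Fix $C\ge5$. Asymptotics are uniform over $0<c\le C$, and constants may depend on $C$. We write *w.o.p.* for "with probability $1-\exp(-\Omega(n^{0.3}))$".

We use Freedman's inequality [20, 1]. Let $N_s$ be a compensated jump martingale of symmetric $m\times m$ matrices, started at zero. If its jumps have spectral norm at most $b$ and its predictable quadratic variation has norm at most $v$, then
$$\mathbb P\big(\sup_s\|N_s\|\ge x\big)\le2m\exp\big(-x^2/(2v+2bx/3)\big).$$

## 3 Main Results

Let $h(x)=x(1+\log(c/x))$. For nonnegative kernels define
$$F_c(W)=\tfrac12\int h(W)-\tfrac16\operatorname{tr}W^3 .$$
Let $c_*$ be the infimum of those $c$ for which $F_c$ has a nonconstant maximizer. We prove that $c_*\ge4$. Its numerical value, about $4.34$, is not used.

**Theorem 3.1.** Let $c\le C$, $n>n_0(C)$ and $\exp(-n^{1/4})\le\delta<1$.

1. In time polynomial in $n$ and $1/\delta$, one can sample from $\mu$ within total variation distance $\delta$, and approximate $Z$ within a factor $1\pm\delta$ with probability at least $3/4$.
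2. Suppose also that $c\le c_1$ for a fixed $c_1<c_*$, and that $n$ is large in terms of $c_1$. The Glauber dynamics for $\mu$, started from the empty graph, is within total variation distance $\delta$ of $\mu$ at all times $t\ge3cn^{3/2}+10\log(2/\delta)$.

The algorithm combines two kinds of auxiliary measure.

**The disordered phase.** Set
$$K=5Ce^{C^2},\qquad M=Ce^{K(C+1)^3},\qquad\varepsilon=1/(4M^4),$$
and let $k(x)=K\min\{1,(x-\varepsilon)_+/\varepsilon\}$. Put $\bar\rho=\min(\rho,C+1)$, and define $\omega$ by $\omega(0)=0$ and $\omega'(\rho)=4\bar\rho^3$. Let
$$X(G)=c_4(G)-\omega(\rho(G)),\qquad\Psi(G)=\frac{n^{3/2}}8\int_{-\infty}^{X(G)}k(x)\,dx .$$
Let $\Omega_0$ be the set of triangle-free graphs with degrees at most $2M\sqrt n$. Define $\pi_0(G)\propto\lambda^{|G|}e^{-\Psi(G)}$ on $\Omega_0$. The penalty $\Psi$ vanishes on $\mathcal D=\{G\in\Omega_0:X(G)\le\varepsilon\}$.

**The ordered phases.** These are used only when $c\ge4$. Put $\eta=10^{-4}$ and $\kappa=1/(18c)$. A partition $\Pi=\{V_1,V_2\}$ is *balanced* if $\big||V_1|-n/2\big|\le\eta n$. Let $\Omega_\Pi$ be the set of triangle-free graphs in which each vertex has at most $\kappa\sqrt n$ neighbors on its own side and at most $2c\sqrt n$ across. For $0<\lambda'\le\lambda$, let $\pi_{\Pi,\lambda'}$ be the measure on $\Omega_\Pi$ with weight $\lambda$ per crossing edge and $\lambda'$ per internal edge.

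**Theorem 3.2.** For large $n$, the Glauber dynamics for $\pi_0$, and for each $\pi_{\Pi,\lambda'}$ with $\Pi$ balanced, has spectral gap at least $1/10$. Under $\pi_{\Pi,\lambda}$, w.o.p. $\Pi$ is the only partition with $G\in\Omega_\Pi$.

**Theorem 3.3.** Under $\mu$, w.o.p. either $G\in\mathcal D$, or $c\ge4$ and $G\in\Omega_\Pi$ for some balanced $\Pi$. If $c\le c_1<c_*$, then w.o.p. $G\in\mathcal D$.

## 4 Showing Rapid Mixing Within a Phase

### 4.1 Curvature and Transient Sets

Put $r_{ef}(G)=r_e(G)r_f(G+e)$. This is symmetric in $e,f$ and vanishes for $e=f$. We say that $G$ has *curvature at least* $\alpha$ if, for all real vectors $(g_e)$,
$$\sum_er_eg_e^2+\sum_{e,f}(r_er_f-r_{ef})g_eg_f\ \ge\ \alpha\sum_er_eg_e^2 .$$

**Definition 4.1.** A set $\mathcal B\subseteq\Omega$ is *transient* if the following holds for every constant $\Lambda$. Uniformly over pairs $e$ and functions $g$ with $\mathbb E_{\pi^e}g^2=1$ and $\mathcal E^e(g)\le\Lambda$, the measure $g^2\pi^e$ gives probability $o(1)$ to $\{G-e\in\mathcal B\}$.

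**Lemma 4.2.** Let $\alpha,C_1>0$ be constants. Suppose the curvature is at least $-C_1$ everywhere, and at least $\alpha$ outside a transient set $\mathcal B$. Then the spectral gap is at least $\alpha-o(1)$.

*Proof.* Let $L$ be the generator. Expand $(Lg)^2$ and apply (2) to each sum over deletions. This gives
$$\mathbb E(Lg)^2=\mathbb E\sum_{e,f}r_{ef}(\nabla_e\nabla_fg)^2+\mathcal E(g)+\mathbb E\sum_{e,f}(r_er_f-r_{ef})\nabla_eg\,\nabla_fg .$$
For $G\ni e$ put $g_e(G)=g(G)-g(G-e)$. The first term equals $\sum_e\pi(e\in G)\mathcal E^e(g_e)$. Hence
$$\mathbb E(Lg)^2\ge\sum_e\pi(e\in G)\Big[\mathcal E^e(g_e)+\alpha\,\mathbb E_{\pi^e}g_e^2-(C_1+\alpha)\,\mathbb E_{\pi^e}g_e^2\mathbf 1_{G-e\in\mathcal B}\Big].$$
If $\mathcal E^e(g_e)\ge(C_1+\alpha)\mathbb E_{\pi^e}g_e^2$, the bracket is at least $\alpha\mathbb E_{\pi^e}g_e^2$. Otherwise transience makes it at least $(\alpha-o(1))\mathbb E_{\pi^e}g_e^2$. Thus $\mathbb E(Lg)^2\ge(\alpha-o(1))\mathcal E(g)$. The chain is irreducible, so applying this to eigenfunctions proves the lemma. ∎

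Call $e$ *addable* if $r_e>0$. Addable pairs $e,f$ *conflict* if $e=f$ or $G+e+f\notin\Omega$. In our families, conflicting pairs share a vertex. Let $N_u$ be the $0$–$1$ conflict matrix of the addable pairs at $u$. Suppose every $N_u\succeq-\beta I$ and all $r_e\le M/\sqrt n$. Then $y_e=r_eg_e$ satisfies
$$\sum_{e,f\text{ conflict}}y_ey_f=\sum_uy^{\mathsf T}N_uy-\sum_ey_e^2\ \ge\ -\frac{(2\beta+1)M}{\sqrt n}\sum_er_eg_e^2 .\tag{3}$$

### 4.2 Burn-in Implies Transience

**Lemma 4.3.** Let $(P_t)$ be a reversible Markov semigroup with Dirichlet form $\mathcal E$. Suppose $\sup_xP_\tau(x,\mathcal B)\le\exp(-n^{1/4})$ for some $\tau\le6\log n$. Then for large $n$ and all $g$,
$$\mathbb Eg^2\mathbf 1_{\mathcal B}\le n^{-2}\,\mathbb Eg^2+2n^{-1/5}\mathcal E(g).$$

*Proof.* Split $g=g_1+g_2$ according to whether the eigenvalue of $-L$ is at most $n^{1/5}$. Then $\mathbb Eg_2^2\le n^{-1/5}\mathcal E(g)$. Also $g_1=P_\tau f$ with $\|f\|_2\le e^{\tau n^{1/5}}\|g\|_2$. Finally,
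$$\mathbb E\mathbf 1_{\mathcal B}(P_\tau f)^2\le\mathbb E f^2P_\tau\mathbf 1_{\mathcal B}\le e^{-n^{1/4}}\mathbb Ef^2.\qquad∎$$

### 4.3 Profiles

In this subsection $M$ is any bounded quantity.

**Definition 4.4.** A symmetric matrix $W$ with entries in $[0,M]$ is an *$M$-profile* of $G$ if each of the following is at most $n^{-1/11}$:
$$\max_v\Big|\int(A-W)(v,y)\,dy\Big|,\quad\|A-W\|_{op},\quad\|A^3-W^3\|_2,\quad\|\mathsf O-e^{-W^2}\|_\square,\quad|c_4-\operatorname{tr}W^4| .$$

**Lemma 4.5.** Let $(G_s)_{s\in[0,1]}$ grow from the empty graph one edge at a time. Suppose that, in some filtration, $e$ is added with predictable intensity $w_s(e)/\sqrt n$, where $0\le w_s\le M$. Then w.o.p., for every $s$, the matrix $W_s=\int_0^sw$ is an $M$-profile of every graph differing from $G_s$ in at most $2n^{1/3}$ pairs.

The proof is in Appendix A.

**Corollary 4.6.**1. Suppose $r_e\le M/\sqrt n$ everywhere. From any start, with or without a pinned edge, the state of the dynamics at time $\tau=6\log n$ has an $M$-profile w.o.p.
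2. From the empty start, at any given time $t$, the matrix $\int_0^te^{t'-t}\sqrt n\,r(G_{t'})\,dt'$ is w.o.p. an $M$-profile of $G_t$.

*Proof.* Reveal the lifetime of each edge at its birth. The edges that are born after time $0$ and survive until $\tau$ form an increasing process. In the time $s=e^{t'-\tau}$ its intensities are $r_e(G_{t'})$, so Lemma 4.5 applies. The probability that more than $n^{1/3}$ unpinned initial edges survive is at most $(n^2e^{-\tau})^{n^{1/3}}$. Part 2 is the same argument without initial edges. ∎

## 5 Proof of Main Result, Theorem 3.1

Each auxiliary measure gives the empty graph probability at least $1/Z\ge e^{-cn^{3/2}/2}$. By Theorem 3.2, its dynamics started from the empty graph is within $\delta'$ of stationarity by time
$$3cn^{3/2}+10\log(1/\delta').\tag{4}$$

### 5.1 Proof of Theorem 3.1, Part 1

Let $Z_0$ and $Z_\Pi$ be the normalizing constants of $\pi_0$ and $\pi_{\Pi,\lambda}$. Let $Z_1=\sum_\Pi Z_\Pi$, summed over balanced partitions, with $Z_1=0$ when $c<4$.

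To estimate $Z_0$, lower $\lambda$ by successive factors $1+n^{-2}$ until it is below $\delta n^{-3}$. There the normalizer is $1+O(\delta/n)$. Each successive ratio is the mean of $(1+n^{-2})^{|G|}\in[1,e]$ under a measure that we can sample. So polynomially many samples give relative error $\delta/100$, with failure probability $\delta/100$.

For $Z_\Pi$, lower only $\lambda'$. At $\lambda'=0$ the normalizer is $(1-e^{-\Omega(\sqrt n)})(1+\lambda)^{|V_1||V_2|}$. Since $Z_\Pi$ depends only on $|V_1|$, at most $n$ such estimates are needed.

Now choose an auxiliary measure with probability proportional to its normalizer, and sample $G$ from it. Accept a sample from $\pi_0$ if $G\in\mathcal D$, and any other sample if $G\notin\mathcal D$. Let $N(G)$ be the number of ordered phases containing $G$. With exact normalizers and samples, the accepted law is proportional to
$$\tilde w(G)=\lambda^{|G|}\big(\mathbf 1_{G\in\mathcal D}+N(G)\mathbf 1_{G\notin\mathcal D}\big).$$

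By Theorem 3.2,
$$\sum_{N(G)\ge2}N(G)\lambda^{|G|}\le e^{-\Omega(n^{0.3})}Z_1,$$
and so $Z_1\le2Z$. Theorem 3.3 then gives
$$\sum_G|\tilde w(G)-Z\mu(G)|\le e^{-\Omega(n^{0.3})}Z .$$
Since $Z_0\le Z$, the acceptance probability is at least $1/4$. Thus $O(\log(2/\delta))$ trials produce the required sample. Multiplying $Z_0+Z_1$ by an empirical acceptance probability estimates $Z$. ∎

### 5.2 Proof of Theorem 3.1, Part 2

By Theorem 3.3 and $\Psi\ge0$, the measures $\mu$ and $\pi_0$ are within $e^{-\Omega(n^{0.3})}$ in total variation. Distance to stationarity is nonincreasing in time. By (4), it therefore suffices to show that the two dynamics agree w.o.p. until time $n^2$.

Apply Corollary 4.6 to the dynamics for $\mu$ on a time grid of mesh $n^{-3}$. W.o.p. at most $n^{1/3}$ jumps occur between grid points, so the errors of the profile $W_t$ are $o(1)$ at all times up to $n^2$. Define
$$Y_t=\int_0^te^{s-t}ce^{-W_s^2}\,ds .$$
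By (K1), $\|Y_t-W_t\|_{op}=o(1)$, and
$$\dot Y=ce^{-Y^2}-Y+o(1)\quad\text{in }L^2 .$$
By Gronwall's inequality, on bounded time intervals $Y$ follows the scalar solution of $\dot y=ce^{-y^2}-y$. That solution converges to the root $q$ of $q=ce^{-q^2}$.

To see that $Y$ then stays near $q$, put $U=Y-q$, $f=U1$ and $g=e^{-qf}-1$. We have $Y^2(x,y)=q^2+qf(x)+qf(y)+U^2(x,y)$, and $fg\le0$. Therefore
$$\int U\cdot(ce^{-Y^2}-q)=2q\langle f,g\rangle+O(\|U\|_2^3)\le O(\|U\|_2^3).$$
It follows that
$$\tfrac{d}{dt}\|U\|_2^2\le-2\|U\|_2^2+O(\|U\|_2^3)+o(1).$$
So $Y_t$ stays arbitrarily close to a constant kernel. Hence $X(G_t)\le\varepsilon/2$ throughout, and all degrees are at most $(c+o(1))\sqrt n$. At such states the two dynamics have the same rates. ∎

## 6 The Disordered Phase

We prove Theorem 3.2 for $\pi_0$. By (1), for addable $e$,
$$\nabla_e\Psi=k(x_e)\big(A^3(e)-\bar\rho^3+O(n^{-3/2})\big),\qquad|x_e-X(G)|=O(1/n).\tag{5}$$
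Also $\nabla_e\Psi\ge-K(C+1)^3$, so $r_e\le M/\sqrt n$. Let $\mathcal B$ consist of the graphs for which $X>\varepsilon/2$ or the adjacency matrix has an eigenvalue below $-\sqrt n/(8M)$.

**Lemma 6.1.** The curvature is at least $-O(1)$ everywhere, and at least $1/2$ outside $\mathcal B$.

*Proof.* If $u$ is one edge short of its degree bound, then $N_u$ is the all-ones matrix. Otherwise it is the identity plus a principal submatrix of the adjacency matrix. So (3) holds with $\beta=2M\sqrt n$ everywhere, and with $\beta=\sqrt n/(8M)$ outside $\mathcal B$.

Nonconflicting pairs contribute $\sum y_ey_f(1-e^{-\nabla_e\nabla_f\Psi})$, which vanishes outside $\mathcal B$. In general,
$$|\nabla_e\nabla_f\Psi|\le O(n^{-1/2})\,m_{ef}+O(n^{-3/2})\,z_ez_f=O(1).$$
Here $m_{ef}$ counts the 4-cycles of $G+e+f$ through both $e$ and $f$, and $z_e=1+A^3(e)\mathbf 1_{X\le1}$. The indicator appears because $k$ is constant above $2\varepsilon$.

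The degree bound gives $\sum_fm_{ef}=O(n)$. If $X\le1$, then $c_4=O(1)$, so $\|A^3\|_2=O(1)$ by (1). Hence $\sum_ez_e^2=O(n^2)$ in all cases. The matrix with entries $|1-e^{-\nabla_e\nabla_f\Psi}|$ therefore has spectral norm $O(\sqrt n)$. Since $y_e^2\le Mr_eg_e^2/\sqrt n$, the lemma follows. ∎

**Lemma 6.2.** Let $0\le W\le M$ be a kernel, and put $\rho=\int W$ and $k=k(\operatorname{tr}W^4-\omega(\rho))$. If
$$W=c\exp\big(-W^2-k(W^3-\bar\rho^3)\big),\tag{6}$$
then $W$ is constant.

*Proof.* Take logarithms in (6) and integrate against $W$. Since $\operatorname{tr}W^4\ge\rho^4$, this gives $\int W\cdot\log(W/c)\le0$. By Jensen's inequality $\rho\le c$, so $\bar\rho=\rho$.

Put $X=\operatorname{tr}W^4-\rho^4\ge0$ and $Q=W^2-\rho^2\ge-\rho^2$. Let $\ell_1\ge\ell_2,\ell_3,\dots$ be the eigenvalues of $W$, with $\ell_1\ge\rho$. Then
$$\operatorname{tr}W^4-\rho\int W^3\ge\operatorname{tr}W^4-\rho\ell_1^3\ge X/4 .$$
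Integrating the logarithm of (6) against $W-\rho$ therefore gives
$$\int(W-\rho)\cdot\big(\log(W/\rho)+Q\big)+kX/4\le0.\tag{7}$$

The integrand is negative only where $\log(W/\rho)$ lies between $0$ and $-Q$. It is therefore at least $-\rho e^{\rho^2}|Q|^2$. Moreover $\|Q\|_2^2\le X$, because $\int W^2\ge\rho^2$. Thus $kX/4\le Ce^{C^2}X$. This forces $X=0$ or $k<K$, and in both cases $X<2\varepsilon$.

Now
$$-\int(W-\rho)\cdot Q=\rho\int W^2-\operatorname{tr}W^3\le\sum_{i\ge2}|\ell_i|^3\le X^{1/4}\|W-\rho\|_2^2 .$$
On the other hand, $\int(W-\rho)\cdot\log(W/\rho)\ge\|W-\rho\|_2^2/M$. Since $X^{1/4}<1/M$, inequality (7) implies $W=\rho$. ∎

**Lemma 6.3.** The set $\mathcal B$ is transient.

*Proof.* Let $\nu=g^2\pi^e$ be as in Definition 4.1. By Lemma 4.3 and Corollary 4.6, $G$ has an $M$-profile $W$ with $\nu$-probability $1-o(1)$. On this event the degree bound is inactive. By (5), the matrix $R=\sqrt n\,r(G)$ is then within $o(1)$ in $L^1$ of
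$$\tilde R=c\,\mathsf O\cdot\exp\big(-k(X(G))(A^3-\bar\rho^3)\big).$$
Both matrices are always bounded by $M$.

We claim that $\mathbb E_\nu\|A-\tilde R\|_\square=o(1)$. Adding a pair $f$ changes $A$, $\mathsf O$ and $A^3$ by $O(n^{-3/2})$ in $L^1$. It changes $X$, and hence $\tilde R$ in $L^1$, by $O(n^{-3/2})(1+A^3(f))$.

Let $\theta(G)$ be the weighted average of the symmetrized matrices $\pm\mathbf 1_{S\times T}$, for $S,T\subseteq[n]$, with weights $\exp\big(\pm n^{5/4}\int_{S\times T}(A-\tilde R)\big)$. There are $2\cdot4^n$ terms, so
$$\int\theta\cdot(A-\tilde R)\ge\|A-\tilde R\|_\square-O(n^{-1/4}),\qquad\|\nabla_f\theta\|_\infty=O(n^{-1/4})(1+A^3(f)).$$
Applying (2) to $\pi^e$,
$$\mathbb E_\nu\sum_{f\in G-e}\theta_f(G)=\mathbb E_{\pi^e}\sum_fr_f\,g(G+f)^2\,\theta_f(G+f).$$
On the right, replacing $g(G+f)^2$ by $g(G)^2$ costs $O(n^{3/4})$. This follows from Cauchy–Schwarz, (2), and the bounds $\mathcal E^e(g)\le\Lambda$ and $|G|+\sum_fr_f=O(n^{3/2})$. Replacing $\theta(G+f)$ by $\theta(G)$ then costs $O(n^{5/4})$, because $\int A^3=O(1)$. Dividing by $n^{3/2}/2$ gives $\mathbb E_\nu\int\theta\cdot(A-R)=o(1)$, which proves the claim.

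By the profile estimates and (K2), $W$ therefore satisfies (6) up to $o(1)$ in cut norm, with $\nu$-probability $1-o(1)$. By (K1) and (K3), every subsequential limit of such kernels solves (6), or is zero if $c\to0$. By Lemma 6.2 the limit is constant. So $A$ is within $o(1)$ of a constant kernel in operator norm, and $X(G)=o(1)$. Both facts persist after deleting $e$. ∎

Lemma 4.2 now gives spectral gap at least $1/2-o(1)$ for $\pi_0$.

## 7 The Ordered Phase

Fix $c\ge4$, a balanced partition $\Pi$, and $\pi=\pi_{\Pi,\lambda'}$. All rates $r_e$ are at most $\lambda$. Call $G$ *full* if it has a $c$-profile and every crossing degree lies between $(4/9-3\eta)c\sqrt n$ and $(1/2+2\eta)c\sqrt n$.

**Lemma 7.1.** From any start, with or without a pinned edge, the state at time $6\log n$ is full w.o.p.

*Proof.* Dominate the chain by independent pairs with birth rate $\lambda$ and death rate $1$. Apply Chernoff's bound to the pairs present during each time interval of length $1/n$. W.o.p. the upper bound on crossing degrees holds throughout $[3\log n,6\log n]$.

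A path of length two from $u$ to the other side uses one internal edge and one crossing edge. So during this period, the number of crossing pairs at $u$ that cannot be added is at most
$$2\kappa(1/2+2\eta)cn+O(\sqrt n)\le(1/18+\eta)n.\tag{8}$$
Consider the survivor process from the proof of Corollary 4.6. For $s\in[n^{-3},1]$, it adds crossing edges at $u$ with total intensity at least $(4/9-2\eta)c\sqrt n$. Freedman's inequality gives the lower bound on degrees, and Corollary 4.6 gives the profile. ∎

In a full graph, the submatrix of the adjacency matrix indexed by $S\times T$ has spectral norm at most
$$\lambda\sqrt{|S||T|}+o(\sqrt n).\tag{9}$$

Let $\mathcal B_u$ be the set of full graphs in which more than $0.51ne^{-0.388c^2}$ vertices on the side of $u$ have no common neighbor with $u$. Let $\mathcal B$ be the union of all the $\mathcal B_u$ and the set of graphs that are not full.

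**Lemma 7.2.** The set $\mathcal B$ is transient.

*Proof.* Lemmas 4.3 and 7.1 handle the graphs that are not full. For $\mathcal B_u$, with $u\in V_1$ say, we use the cavity dynamics, which freezes $H=G-u$ and updates only pairs at $u$. We may assume that $H$ comes from a full graph, since otherwise $\mathcal B_u$ cannot be reached. As before, (8) holds at $u$ w.o.p. throughout $[3\log n,6\log n]$.

Consider the crossing edges at $u$ that are born in this period and survive to its end. Let $U_s\subseteq V_1\setminus\{u\}$ consist of the vertices not adjacent in $H$ to the endpoint of any such edge born so far. The fullness bound gives at least $(4/9-3\eta)c\sqrt n\,|U_s|$ edges from $U_s$ to $V_2$. By (8) and (9), at most $(1/18+\eta)c\sqrt n\,|U_s|+o(n^{3/2})$ of them end at vertices unavailable to $u$.

In the survivor time $s$, the drift of $|U_s|$ is therefore at most
$$-(7/18-4\eta)c^2|U_s|+o(n).$$
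The jumps and their total rate are both $O(\sqrt n)$. Freedman's inequality applied to $e^{0.388c^2s}|U_s|$ gives $|U_1|\le|V_1|e^{-0.388c^2}+o(n)$ w.o.p.

So Lemma 4.3 applies to $\mathcal B_u$ with the cavity Dirichlet form $\mathcal E^e_u$. Sum over $u$, using $\sum_u\mathcal E^e_u=2\mathcal E^e$. ∎

*Proof of Theorem 3.2 for ordered phases.* Split $N_u$ into blocks according to the two sides. Each diagonal block is either all ones, or the identity plus the adjacency matrix of a graph with degrees at most $\kappa\sqrt n$. The off-diagonal block is a submatrix of the adjacency matrix. By (3), the curvature is at least $-O(1)$ everywhere.

Outside $\mathcal B$, bound the off-diagonal block by (9). Then (3), with $c$ in place of $M$, gives curvature at least
$$1-2c\kappa-1.02\,c^2e^{-0.194c^2}-o(1)\ge1/8 .$$
The last inequality holds because $2c\kappa=1/9$, and $c^2e^{-0.194c^2}<0.72$ for $c\ge4$. Lemma 4.2 gives the gap.

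It remains to prove uniqueness of the partition. By stationarity, a sample is full w.o.p. Suppose a full $G$ also lies in $\Omega_{\Pi'}$, where $\Pi'=\{V_1',V_2'\}\ne\Pi$. Consider the pairs of sets
$$(V_1\cap V_1',\,V_2\cap V_2')\quad\text{and}\quad(V_1\cap V_2',\,V_2\cap V_1').$$
Each pair has nonempty union, and one of them, say $(S,T)$, has $|S|+|T|\le n/2$. Every vertex of $S$ has at least $((4/9-3\eta)c-\kappa)\sqrt n\ge c\sqrt n/3$ neighbors in $T$, and conversely. So the $S\times T$ block has norm at least $c\sqrt n/3$. But (9) bounds this norm by $(c/4+o(1))\sqrt n$, a contradiction. ∎

## 8 The Cavity Method

### 8.1 Concentration in the Cut Metric

Let $W_{a,b}$ be the kernel equal to $a$ within two halves of $[0,1]$ and to $b$ between them.

**Proposition 8.1.** Up to relabeling, every maximizer of $F_c$ is either constant or equal to $W_{a,b}$ with $a<b$. In the latter case $c>4$, $\ 0.986c\le b\le c$, and $c^2a/4\le0.007$.

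The proof is in Appendix B.

Given $G\sim\mu$, give its edges independent uniform labels $s_e\in[0,1]$. Let $G_s$ consist of the edges with label at most $s$.

**Proposition 8.2.** Suppose $c=c_n\to c_\infty>0$, and fix $\xi>0$. Then the following hold w.o.p.

1. Each $G_s$ has a profile with entries at most $cs$.
2. $\sup_s\|A(G_s)-sA(G)\|_\square=o(1)$.
3. After a permutation, $A(G)$ is within $\xi$ in cut norm of a constant or two-block maximizer of $F_{c_\infty}$.

*Proof.* Let $\mathsf m$ be $Z$ times the law of the labeled graph. Put
$$Z_s(H)=\sum_{G\supseteq H}\big(\lambda(1-s)\big)^{|G\setminus H|},$$
summed over triangle-free $G$. The intensity of $e$ at time $s$ is $\lambda Z_s(G_s+e)/Z_s(G_s)\le\lambda$. So Lemma 4.5 gives profiles $W_s\le cs$, which is Part 1.

Given $G$, Hoeffding's inequality and a union bound over cuts and a grid of times give Part 2, with error $O(n^{-0.1})$. By (K1), uniformly in $s$,
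$$\|A(G_s)-sW_1\|_\square+\|\mathsf O(G_s)-e^{-s^2W_1^2}\|_\square=O(n^{-1/22}).\tag{10}$$

For a positive matrix $W$, let $\mathsf Q_W$ be the law of the process that adds each pair $e$ creating no triangle with intensity $W(e)e^{s^2W^2(e)}/\sqrt n$. Then
$$\log\frac{d\mathsf Q_W}{d\mathsf m}=\sum_{e\in G}\Big[\log\frac{W(e)}c+s_e^2W^2(e)\Big]-\int_0^1\sum_{e\text{ addable}}\frac{W(e)e^{s^2W^2(e)}}{\sqrt n}\,ds.\tag{11}$$

*Upper bound.* Use (K4) to average $W_1$ over at most $\log n$ parts. Round the values up to positive multiples of $c/\lceil\log n\rceil$, and call the result $W$. Then $\|W-W_1\|_\square=o(1)$, and there are $e^{o(n^{3/2})}$ possibilities for $W$. Using (10) on each block, (11) equals
$$\frac{n^{3/2}}2\Big[\int W\cdot\log\frac Wc+\frac13\operatorname{tr}W^3-\int W+o(1)\Big]=-n^{3/2}\big(F_c(W)+o(1)\big).\tag{12}$$
Since $\mathsf Q_W$ is a probability measure, the labeled graphs that satisfy (10) and produce $W$ have $\mathsf m$-mass at most $\exp(n^{3/2}(F_c(W)+o(1)))$.

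*Lower bound.* Let $W$ be a maximizer of $F_{c_\infty}$, discretized on $[n]$, and run $\mathsf Q_W$. By Lemma 4.5 and (K1), w.o.p. its profiles satisfy
$$\|W_s-sW\|_{op}\le o(1)+O(1)\int_0^s\|W_t-tW\|_{op}\,dt .$$
By Gronwall's inequality the left side is $o(1)$. So (11) equals (12) with $\mathsf Q_W$-probability $1-o(1)$. Hence $Z\ge\exp(n^{3/2}(\max F_{c_\infty}-o(1)))$.

By (K3), kernels at a fixed cut distance from all maximizers lose a fixed amount in $F_{c_\infty}$. Comparing the two bounds proves Part 3. ∎

### 8.2 Controlling the Cavity Vertex

**Lemma 8.3.** If $c\ge4$, $b\ge0.98c$ and $x,y\ge1/(10c)$, then
$$h(x)+h(y)-bxy/2\le c-0.024 .$$

*Proof.* Assume $x\le y$. Put $\beta=0.49c^2\ge7.84$ and $\zeta=\beta x/c\ge0.049$. It suffices to bound the left side by $0.994c$.

If $\zeta\ge1$, then $\beta xy/c^2\ge(x+y)/c-1/\beta$. The left side is then at most $c(2/e+1/\beta)<0.87c$.

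If $\zeta\le1$, maximizing over $y$ bounds the left side by
$$c\Big(1-\zeta\Big[\frac{1-e^{-\zeta}}\zeta-\frac{1+\log(7.84/\zeta)}{7.84}\Big]\Big).$$
Both fractions decrease in $\zeta$. The bracket is at least $0.906-0.775$ on $[0.049,0.2]$, and at least $0.632-0.596$ on $[0.2,1]$. On both intervals, $\zeta$ times the bracket exceeds $0.006$. ∎

*Proof of Theorem 3.3.* It suffices to consider sequences $c\to c_\infty$. If $c_\infty=0$, the profile constructed in Proposition 8.2 tends to zero, so $G\in\mathcal D$. Likewise $G\in\mathcal D$ whenever its profile is close enough to a constant kernel. This proves the second assertion. It remains to treat the event that $A(G)$ is $\xi$-close to a nonconstant maximizer. In that case $c>4$ for large $n$.

We choose small constants $\gamma$, then $\theta$, then $\xi$. Below, "small" means arbitrarily small under these choices. Put $\xi'=4\xi/\gamma$.

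*A common partition.* As a function of $G_\gamma$ alone, choose halves $V_1,V_2$ and a nonconstant maximizer $W_{a,b}$ laid out on them, such that $\|A(G_\gamma)-\gamma W_{a,b}\|_\square\le2\xi$. Fix a vertex $v$, and condition on $G_\gamma$ and on $H=G-v$. By Proposition 8.2, we may assume that

- $\|A(H)-W_{a,b}\|_\square\le\xi'$;
- all degrees in $H$ are at most $2c\sqrt n$;
- $v$ has at most $2\gamma c\sqrt n$ neighbors in $G_\gamma$.

The other neighbors of $v$ form an independent set $I$ of $H$, with weight $(\lambda(1-\gamma))^{|I|}$. It must avoid a given set of $O(\gamma n)$ vertices. We may discard the event $|I|>2c\sqrt n$.

*The total weight.* Restrict to $I\subseteq V_1$. This side spans at most $(a/8+\xi')n^{3/2}$ edges. By Harris's inequality, the total weight is at least
$$\exp\Big(\frac{\sqrt n}2\big(c-c^2a/4-\text{small}\big)\Big).\tag{13}$$

*The weight of split neighborhoods.* Suppose $I$ has $i=x\sqrt n/2$ vertices in $V_1$ and $j=y\sqrt n/2$ in $V_2$, with $x,y\in[1/(10c),4c]$. Choose its vertices in $V_1$ one by one. Let $U\subseteq V_2$ be the set of vertices adjacent to none of those chosen so far.

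By the cut-norm bound, all but $\sqrt{\xi'}\,n$ choices of the next vertex remove at least $(b|U|-\sqrt{\xi'}\,n)/\sqrt n$ vertices from $U$. The fraction of sequences with at least $\theta\sqrt n$ exceptional choices is at most $2^i(3\sqrt{\xi'})^{\theta\sqrt n}$. For small $\xi$, these sequences contribute total weight at most $1$.

Every other sequence ends with $|U|\le\frac n2(e^{-bx/2}+\text{small})$. Their total weight is at most
$$\frac{(\lambda|V_1|)^i}{i!}\,\max_U\frac{(\lambda|U|)^j}{j!}\le\exp\Big(\frac{\sqrt n}2\big(h(x)+h(y)-bxy/2+\text{small}\big)\Big).$$
Compare this with (13), using Lemma 8.3 and Proposition 8.1, and sum over $(i,j)$. With probability $1-e^{-\Omega(\sqrt n)}$, the vertex $v$ has at most $\sqrt n/(19c)$ neighbors in one of the two sides.

*Correcting the partition.* Let $R_v$ be the set of vertices with fewer than $\sqrt n$ crossing neighbors in $H$. Then $|R_v|=O(\xi'n)$. The set $I$ is dominated by independent sampling with probability $\lambda$. So with probability $1-e^{-\Omega(\sqrt n)}$, the number of neighbors of $v$ in $R_v$ is a small multiple of $\sqrt n$.

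Take a union bound over $v$. Move each vertex, if necessary, to a side in which it has at most $\sqrt n/(19c)$ neighbors. Every moved vertex other than $v$ belongs to $R_v$. The new partition $\Pi$ is therefore balanced, and every internal degree is at most $\sqrt n/(18c)$. Hence $G\in\Omega_\Pi$. ∎

## Appendix A. Proof of Lemma 4.5

Write $A_s=A(G_s)$. The matrix martingale $(A_s-W_s)/\sqrt n$ has jumps of spectral norm $1$ and quadratic variation at most $M\sqrt n$. The same bounds hold for each of its row sums. Freedman's inequality with $x=n^{0.4}$ bounds the first two errors in Definition 4.4 by $n^{-0.1}$ w.o.p. Stop the process if these bounds fail or if $c_4>M^4+1$.

Before stopping, (1), (K1) and the identity
$$A^3-W^3=A^2(A-W)+A(A-W)W+(A-W)W^2$$
give $\|A^3-W^3\|_2=O(n^{-0.1})$.

The drift of $c_4-\operatorname{tr}W^4$ is $4\int w\cdot(A^3-W^3)=O(n^{-0.1})$. Its martingale part has jumps $O(1/n)$. Since $c_4$ is increasing with drift $O(1)$, the quadratic variation is also $O(1/n)$. So this error is $O(n^{-0.1})$ w.o.p., and the stopping does not occur.

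Now let $Y=\mathsf O\cdot e^{W^2}$. A pair $uv$ with no common neighbor acquires one at rate $(Aw+wA)(u,v)$. The drift of $Y$ is therefore
$$Y\cdot\big((W-A)w+w(W-A)\big),$$
which has $L^2$ norm $O(n^{-0.1})$.

For fixed $S,T$, the martingale part of $\sum_{S\times T}Y(u,v)$ has jumps $O(\sqrt n)$ and quadratic variation $O(n^{5/2})$. It exceeds $n^{1.9}$ with probability $e^{-\Omega(n^{1.3})}$. A union bound over $S,T$ gives $\|Y-1\|_\square=O(n^{-0.1})$. By (K2), $\|\mathsf O-e^{-W^2}\|_\square=O(n^{-0.1})$.

Finally, changing $2n^{1/3}$ pairs changes the normalized degrees, $A$ in operator norm, $\mathsf O$ in $L^1$, and $c_4$ by $O(n^{-1/6})$. The bound for $A^3$ follows as above. ∎

## Appendix B. Proof of Proposition 8.1

Truncating a kernel at $c$ does not decrease $F_c$, so maximizers exist by (K3). Let $W$ be one. Put
$$d=W1,\qquad\rho=\int W,\qquad t(x)=\int W(x,y)W^2(x,y)\,dy,\qquad t=\operatorname{tr}W^3 .$$

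**Step 1: variations.** Since $h'(0)=\infty$, pointwise variation gives $W=ce^{-W^2}$. Next vary the vertex measure to $(1+\epsilon f)\,dx$, where $\int f=0$. The first variation shows that $d(x)+t(x)/2$ is constant, which is the equal-worth condition of [19]. The second variation has kernel $h(W)-W\cdot W^2=W$. So $\langle f,Wf\rangle\le0$ whenever $\int f=0$, and $W$ has exactly one positive eigenvalue $\ell$.

Write $W=u-P$, where $u(x,y)=\ell\varphi(x)\varphi(y)$, $\varphi>0$, $\|\varphi\|_2=1$, $P\succeq0$ and $P\varphi=0$. The kernel $Q=P/u$ is positive semidefinite and at most $1$. Cauchy–Schwarz applied to its averages over rectangles gives $|Q|\le1$.

The kernel $d(x)d(y)/\rho-W$ is also positive semidefinite, so the same argument gives $W\le2d(x)d(y)/\rho$. Put $\chi=\varphi/\int\varphi$. The eigenvalue equation and the first variation then give
$$\chi\le2d/\rho\le2+t/\rho .$$

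Let $z=t/\rho$. We have $t=\int W\cdot\log(c/W)$, so $c\ge\rho e^z$ by Jensen's inequality. Also
$$\rho(2+4z/3)=4F_c(W)\ge4F_c(W_{0,c})=c .$$
Hence $e^z\le2+4z/3$, which gives $z\le3/2$ and $\chi\le7/2$.

**Step 2: the odd part of the entropy.** Let
$$\psi(m)=\tfrac12\big[(1+m)\log(1+m)+(1-m)\log(1-m)\big].$$
Pointwise,
$$h(W)=h(u)+P\cdot\log(u/c)-u\cdot\sum_{j\ge2}\frac{Q(x,y)^j}{j(j-1)} .$$
The even terms of the series sum to $\psi(Q)$. By the Schur product theorem, the odd terms have nonnegative integrals against $u$.

Write $u=\bar u\chi(x)\chi(y)$, where $\bar u=\int u\le\ell\le c$. Let $\sigma=\log\chi-(\chi-1)/2$. Since $P\chi=0$,
$$\int P\cdot\log\frac uc\le2\langle1,P\sigma\rangle-\langle1,P1\rangle\le\langle\sigma,P\sigma\rangle\le\bar u\int\chi\sigma^2\le\bar u\int\chi\log\chi.\tag{14}$$

The last inequality is strict unless $\chi\equiv1$. To prove it, put $y=-\log\chi$. Since $\int\chi=1$, it suffices to check that $\sigma^2<e^y-1-y$ for $y\ne0$.

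- For $y\ge2$, use $|\sigma|\le y$.
- For $0<y\le2$, use $|\sigma|\le y/2+y^2/4$. The square of this bound is at most $y^2/2+y^3/6+y^4/24$.
- For $1<\chi\le7/2$, use $0\le\sigma\le|y|/2$ and $y^2/2-|y|^3/6>y^2/4$.

**Step 3: the even part.** Let $s=\|P\|_2$. For $x>0$ define
$$J(x)=h(x)+j(x),\qquad j(x)=\max_{0\le m\le1}\big[sx^2(m^2-1)/2-x\psi(m)\big].$$
The maximizer $m$ is unique, and $j$ is continuously differentiable. We claim that $J-h/2$ is concave.

Since $h''=-1/x$, we need $xj''\le1/2$. Put $\beta=sx$. For $\beta<1$ we have $j''=-s$. For $\beta>1$, write $m=\tanh\zeta$, so that $\beta=\zeta\coth\zeta$, and put $y=\beta(1-m^2)=2\zeta/\sinh2\zeta$. Differentiation gives
$$xj''=\frac{y(\beta-1)}{1-y}.$$
The required bound is $y(2\beta-1)\le1$. It follows from $\zeta\coth\zeta\le1+\zeta^2/3$ and $\sinh2\zeta\ge2\zeta+4\zeta^3/3$.

Jensen's inequality now gives $\int J(u)\le J(\bar u)-\bar u\int\chi\log\chi$. We also have $h(u)-u\cdot\psi(Q)\le J(u)+s(|u|^2-|P|^2)/2$ pointwise, and $t\ge\ell^3-s^3$. Combining these with (14),
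$$2F_c(W)\le J(\bar u)+\frac s2(\ell^2-s^2)-\frac13(\ell^3-s^3).$$

Let $m$ be the maximizer at $\bar u$. Put $v=m\bar u$ and $g(x)=x^3/3-sx^2/2$. The right side above equals
$$2F_c(W_{\bar u-v,\bar u+v})+g(\bar u)-g(v)-g(\ell)+g(s).$$
The function $g$ decreases on $[0,s]$ and increases afterwards, and $v\le\bar u\le\ell$. So the four $g$-terms have nonpositive sum.

Since $W$ is a maximizer, equality holds throughout. Thus $\chi\equiv1$, the kernel $P$ has rank at most one, and $|P|=v$ almost everywhere. As $P1=0$, we conclude that $W=W_{a,b}$ with $a\le b$.

**Step 4: numerical bounds.** Suppose $a<b$. Then
$$a=ce^{-(a^2+b^2)/2},\qquad c=be^{ab},\qquad4F_c(W)=a+b+ab^2+a^3/3 .$$
With $x=\log(b/a)=(b-a)^2/2$, we get $b=\sqrt{2x}/(1-e^{-x})\ge2$. Expanding $be^{ab}$ to third order gives
$$0\le4F_c(W)-c\le a-a^2b^3/2\le1/16 .$$
In particular $ab^3\le2$.

The constant kernel $1$ has value $1/3+(\log c)/2$. This exceeds $c/4+1/64$ at $c=2$ and at $c=4$, and hence on $[2,4]$ by concavity. Since $c\ge b\ge2$, we must have $c>4$.

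Now $4<be^{2/b^2}$ gives $b>3.3$. We also have $ab\le b^2e^{2/b^2-b^2/2}$, and this bound decreases in $b$. It gives $ab\le0.057$, hence $b>3.77$, and then $ab\le0.014$. Therefore $b\ge0.986c$, and
$$c^2a/4\le(c^3/4)e^{-0.486c^2}\le0.007.\qquad∎$$
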